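\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\SF}{\textsf{SF}}
\newcommand{\MSF}{\textsf{MSF}}
\newcommand{\Kill}{\textsf{kill}}
\newcommand{\Cand}{\mathrm{Cand}}
\newcommand{\Act}{\mathrm{Act}}
\newcommand{\rd}{\mathrm{rd}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\polylog}{polylog}

\title{Faster Worst-Case Dynamic Spanning Forest:\\ Monte Carlo, Las Vegas, and Deterministic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give three algorithms that keep a spanning forest of an $n$-node graph up to date as edges are inserted and deleted. All three have worst-case update time and tolerate an adaptive adversary.

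The first is Monte Carlo and takes $O(\log^4 n\log\log n)$ time per update. This is within a $\log\log n$ factor of the best bound known against an \emph{oblivious} adversary [Gibb, Kapron, King and Thorn '15; Wang '15]. The second is Las Vegas and takes $\log^{9+o(1)}n$ time with high probability. The previous polylogarithmic bounds against adaptive adversaries [Meierhans and Probst Gutenberg '25; Meierhans, Probst Gutenberg and Yeh '26] have large unspecified exponents. The third is deterministic, maintains a \emph{minimum} spanning forest, and takes $2^{O(\sqrt{\log n})}$ time. Earlier deterministic subpolynomial algorithms use expander constructions whose best known overhead is $2^{O(\sqrt{\log n\log\log n})}$.

All three come from one reduction to a problem about node deletions in a fixed graph. The first and third algorithms use no expanders. We do not obtain a deterministic polylogarithmic bound, but we reduce it to a static problem of packing edge-disjoint cycles.
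\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{dynamic spanning forest} (\SF) algorithm holds a spanning forest $F$ of a changing undirected graph $G$ with $n$ nodes. It has three operations.
\begin{itemize}
\item \textsc{Preprocess}$(G)$ reads the initial graph, which has $m$ edges, and returns $F$.
\item \textsc{Insert}$(u,v)$ adds an edge to $G$ and reports how $F$ changes.
\item \textsc{Delete}$(u,v)$ removes an edge from $G$ and reports how $F$ changes.
\end{itemize}
In the \emph{minimum spanning forest} (\MSF) version, edges have weights and $F$ must have minimum weight. We study \emph{worst-case} update time, which bounds the cost of every single update. An adversary is \emph{oblivious} if it fixes the updates beforehand, and \emph{adaptive} if it may choose each update after looking at $F$.

For a long time the best worst-case bound was $O(\sqrt n)$ \cite{Fre85,EGIN97}, although polylogarithmic amortized bounds were known \cite{HK99,HLT01}. Kapron, King and Mountjoy \cite{KKM13} obtained $O(\log^5 n)$, later reduced to $O(\log^4 n)$ \cite{GKKT15,Wan15}. These algorithms are Monte Carlo and need an oblivious adversary. Nanongkai and Saranurak \cite{NS17} gave algorithms against adaptive adversaries with update time $O(n^{0.4+o(1)})$ (Monte Carlo) and $O(n^{0.49306})$ (Las Vegas). Independently, Wulff-Nilsen \cite{Wul17} obtained $O(n^{1/2-\epsilon})$ for \MSF. The bound then fell to $n^{o(1)}$, first with randomization \cite{NSW17} and then without \cite{CGL20,GRST21}.

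Recently, Meierhans and Probst Gutenberg \cite{MP25} gave a Las Vegas algorithm with polylogarithmic worst-case update time against adaptive adversaries. Together with Yeh \cite{MPY26}, they obtained randomized polylogarithmic bounds for \MSF{} and 2-edge connectivity as well. The main theorems of both papers leave the exponent unspecified, and their ingredients make it large. For example, \cite{MP25} uses the expander decomposition of \cite{SW19}, which costs $O(\log^7 n)$ per edge at the required conductance $\phi=\Theta(1/\log^3 n)$. It also uses the pruning algorithm of \cite{MPS25}, which removes $\phi^{-2}\polylog n$ nodes per deletion. The removed edges must be decomposed again, and the product of these two bounds already exceeds $\log^{13}n$. (Later decompositions \cite{ADK23,Vau26} save some logarithmic factors.) So the known bounds against adaptive adversaries remained far above those against oblivious ones.

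The known deterministic $n^{o(1)}$ bounds all go through expander decompositions or expander embeddings. The smallest overhead we know for a deterministic decomposition is $2^{O(\sqrt{\log n\log\log n})}$, shown in the distributed setting \cite{CS20}. The reduction in \cite{MPY26} inherits the overhead of whichever decomposition it is given.

\paragraph{Our Contributions.}
We improve the update time in each of the three settings. The first result nearly closes the gap between the two kinds of adversary.

\begin{thm}\label{thm:mc}
For every constant $c$, there is a Monte Carlo dynamic \SF{} algorithm with preprocessing time $O((n+m)\log^2 n)$ and worst-case update time $O(\log^4 n\log\log n)$. Against any adaptive adversary, with probability at least $1-n^{-c}$, it is correct throughout the first $n^c$ updates.
\end{thm}

\begin{thm}\label{thm:lv}
There is a Las Vegas dynamic \SF{} algorithm that is always correct. With high probability, preprocessing takes $(n+m)\log^{4+o(1)}n$ time. Against any adaptive adversary, each update takes $\log^{9+o(1)}n$ time with high probability.
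\end{thm}

\begin{thm}\label{thm:det}
There is a deterministic dynamic \MSF{} algorithm with preprocessing time $(n+m)2^{O(\sqrt{\log n})}$ and worst-case update time $2^{O(\sqrt{\log n})}$.
\end{thm}

In Theorems~\ref{thm:mc} and~\ref{thm:lv}, the adversary may even see every random bit used so far. Theorems~\ref{thm:lv} and~\ref{thm:det} hold for update sequences of any length. For Theorem~\ref{thm:mc}, a general way to pass from polynomial to unbounded sequences is given in \cite[Section~4.3]{NS17}. We have not tried to optimize constant factors.

\paragraph{What remains open.}
The result one would most like is a deterministic algorithm with polylogarithmic worst-case update time, and we fall short of it. By Theorem~\ref{thm:packing}, it would follow, even for \MSF, from a deterministic near-linear-time algorithm for this static task: in a multigraph with $m$ edges and sufficiently large polylogarithmic average degree, find $m/\polylog m$ edge-disjoint cycles.

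\paragraph{Related techniques.}
Our reduction is a streamlined form of the hierarchy of \cite{MP25}. We take from that paper its central idea: repairs are passed between levels as insertions only, so that deletions never multiply. Cutting an Euler tour into blocks is familiar from \cite{KKPT16}. The cycle packing used for Theorem~\ref{thm:det} is essentially that of Parter and Yogev \cite{PY19}, and its pairing step resembles \cite{BKW03}.

The randomized algorithms use personalized PageRank vectors \cite{ACL06}. Comparing walks from neighboring nodes through entropy is a known method in probability \cite{BDKY15}, and a related argument was recently used in property testing \cite{FR26}. We also use a discrete form of Indyk's $\ell_1$ sketch \cite{Ind06}, correlated sampling \cite{KT02}, and an edge-sampling lemma in the spirit of \cite{KKT95}. Our pruning procedure draws on proactive sampling \cite{BBP22} and on random thresholds in cup games \cite{BFK19}.

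\section{Overview}

When a tree edge is deleted, we must find a replacement or conclude that there is none. A non-tree edge can be left out of this search as long as it lies on a cycle whose other edges are in the search or in the forest. We call such an edge \emph{dormant}. An \emph{edge filter} is a data structure that makes about three quarters of the edges dormant, and wakes up at most $\beta$ of them after each deletion.

We stack $O(\log n)$ filters, each working on the edges that the one above it left active. Woken edges are treated like new insertions, and smaller filters are rebuilt more often to absorb them. At the bottom only $O(\beta\log n)$ edges remain, and we scan them all. Each update produces $O(\beta\log n)$ new edges, and each of these takes part in $O(\log n)$ rebuilds. If building a filter costs $t_p$ per edge, the update time is therefore about $\beta t_p\log^2 n$.

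\paragraph{The Monte Carlo Algorithm (Details in Section~\ref{sec:mc}).}
We keep a random subgraph $H$ active and consider random walks of expected length $O(\log n)$ in $H$. These walks need not mix. However, their entropy is at most $O(\log n)$, and this forces the walks from the two ends of a typical edge to have nearly the same endpoint distribution. A sketch identifies these edges, and we make them dormant.

The ends of such an edge stay connected in $H$ as long as both walks are unlikely to meet a deleted node. By reversibility, we can find the endangered nodes by running walks \emph{from} each deleted node. Random thresholds prevent many nodes from being woken at once. This gives $\beta=O(\log n)$ and $t_p=O(\log n\log\log n)$.

\paragraph{The Las Vegas Algorithm (Details in Section~\ref{sec:lv}).}
A sketch can err without our noticing, so now we need an explicit proof of connectivity. We use longer walks to split the graph into clusters inside which they do mix, and keep a tree in each cluster. When a tree breaks, a walk from a smallest piece reconnects it with constant probability.

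\paragraph{The Deterministic Algorithm (Details in Section~\ref{sec:det}).}
Here we find the cycles explicitly. We repeatedly pack edge-disjoint cycles and make the heaviest edge of each one dormant. A deletion breaks only a few cycles of each packing.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:reduction} defines filters and proves the reduction. Section~\ref{sec:walks} develops the tools for random walks. Sections~\ref{sec:mc}, \ref{sec:lv} and~\ref{sec:det} construct the three filters. The last of these does not use Section~\ref{sec:walks}.

\section{Preliminaries}\label{sec:prelim}

We work on a word RAM with $\Theta(\log n)$-bit words, where a uniform random integer from a given range takes constant time to draw. We assume that $n$ exceeds a suitable constant. \emph{With high probability} (w.h.p.) means with probability at least $1-n^{-c}$ for any desired constant $c$. Here $n$ is always the number of nodes of $G$, even when we work on a smaller graph.

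The graph $G$ is simple. We write $G_t$ and $F_t$ for the graph and the forest after update $t$. Ties between weights are broken by a fixed order on node pairs. Auxiliary graphs may have parallel edges and loops. A loop adds two to the degree and counts as a cycle.

The \emph{Euler tour} of a tree is a sequence in which each node appears once and each edge twice. The nodes between the two appearances of an edge $f$ form one of the two subtrees obtained by removing $f$. The tour of a forest is the concatenation of the tours of its trees. A position in it is a pair (name of tree, index), and positions are compared lexicographically.

\begin{fact}[\cite{HK99,Tar97,ST83}]\label{fact:trees}
A forest can be maintained deterministically under links, cuts, and marking or unmarking of nodes, so as to answer the following queries: the tree containing a node; the positions of a node or edge in the tour; the number of marked nodes in a tree, and one such node; and the heaviest edge on a path. Each operation takes $O(\log n)$ worst-case time.
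\end{fact}

We also use Chernoff bounds and two standard inequalities. Pinsker's inequality states that $\mathrm{KL}(p\|q)\ge\|p-q\|_1^2/2$. Ville's inequality states that a nonnegative supermartingale starting at $1$ ever reaches $x$ with probability at most $1/x$.

\section{Reduction to Edge Filters}\label{sec:reduction}

\begin{defn}[Edge filter]\label{def:filter}
An \emph{edge filter} has parameters $D\ge2$ and $\beta,t_p,t_u\ge1$, which may depend on $n$. Its input is a multigraph $A$ with $M\le n^2$ edges, $N=\lceil 2M/D\rceil$ nodes and maximum degree at most $D$.
\begin{itemize}
\item Preprocessing takes $O(t_pM)$ time and declares at most $M/4+\beta$ edges \emph{active}. The other edges are \emph{dormant}.
\item $\Kill(z)$ declares a node $z$ \emph{dead}. It takes $O(t_u)$ time and returns at most $\beta$ dormant edges, which become active. Each node is killed at most once.
\end{itemize}
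After every operation, the following \emph{cycle condition} holds: each dormant edge $e$ lies on a cycle that has no dead node and whose other edges are active. The filter is \emph{weighted} if, in addition, those other edges are lighter than $e$.

A \emph{Monte Carlo} filter always meets the time and size bounds, and w.h.p.\ satisfies the cycle condition throughout. A \emph{Las Vegas} filter meets all requirements unless it announces that it \emph{gives up}, and w.h.p.\ it never does. In both cases, each killed node may depend on all earlier random choices.
\end{defn}

Note that $N\le 3M/D$ whenever $M\ge D$. This section proves the following.

\begin{thm}\label{thm:reduction}
An edge filter yields a dynamic \SF{} algorithm with worst-case update time
\[
O\big(\beta(t_p+\log n)\log^2 n+t_u\log n\big)
\]
and preprocessing time $O((n+m)\log^2 n+(m+\beta\log n)(t_p+\log n))$. A weighted filter yields a dynamic \MSF{} algorithm. The algorithm has the same type as the filter: deterministic, Monte Carlo in the sense of Theorem~\ref{thm:mc}, or Las Vegas in the sense of Theorem~\ref{thm:lv}.
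\end{thm}

\subsection{Block Graphs}

Fix a graph $G$, a spanning forest $F$, and a set $I$ of $M$ non-tree edges. Sort the $2M$ ends of these edges by position in the tour of $F$. Cut the sorted list into \emph{blocks} of $D$ consecutive ends; the last block may be shorter. The \emph{block graph} of $(F,I)$ has the blocks as nodes, and each edge of $I$ joins the blocks containing its two ends. It is a valid input for a filter.

Deleting an edge of $I$ \emph{damages} the blocks containing its ends. Deleting an edge $f\in F$ damages a block if an appearance of $f$ lies between the first and last ends in that block. Other deletions damage nothing. Thus a deletion damages at most two blocks, and we can find them by binary search in $O(\log n)$ time.

\begin{lem}\label{lem:lift}
Suppose some edges of $G$ have been deleted. Let $Q$ be a cycle of the block graph with no damaged block, and let $e\in Q$. Then $e$ lies on a cycle of $G$ that consists of undeleted edges of $Q\cup F$. If $F$ is the minimum spanning forest and $e$ is the heaviest edge of $Q$, then $e$ is the heaviest edge of this cycle.
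\end{lem}

\begin{proof}
Let $C$ be the symmetric difference of the fundamental cycles, with respect to $F$, of the edges of $Q$. Then $C\setminus F=Q$, and every degree in $C$ is even. So $e$ lies on a cycle within $C$. No edge of $Q$ has been deleted, since its blocks are undamaged.

Consider $f\in C\cap F$. It lies on the fundamental cycle of an edge $g$ exactly when one end of $g$, but not the other, lies between the two appearances of $f$. Hence an odd number of the ends of $Q$ lie between these appearances. Each block on $Q$ contains exactly two ends of $Q$, so some such block has one end inside this interval and one outside. Deleting $f$ would have damaged that block. Therefore $f$ is undeleted.

Finally, if $F$ is minimum, then $f$ is lighter than any edge of $Q$ whose fundamental cycle contains it.
\end{proof}

\subsection{The Algorithm}

Let $h=\lceil2\log n\rceil$ and $\rho=16h\beta+1$. We keep a list of edges called the \emph{journal}. An edge is appended whenever it becomes a non-tree edge, and whenever it is returned by a $\Kill$ operation. Let $J(s,t]$ be the set of edges appended during updates $s+1,\dots,t$.

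\paragraph{Versions.}
For each level $i\in\{1,\dots,h\}$ and each multiple $s\ge0$ of $2^i$, a \emph{version} $X$ of level $i$ starts right after update $s$. It is \emph{live} at times $s\le t<s+2^{i+2}$. It is \emph{ready} from time $s+2^i$ on, or from time $0$ on if $s=0$. Hence each level has at most four live versions, and
\begin{equation}\label{eq:recent}
\text{the newest version of level $i$ that is ready at time $t$ started after time $t-2^{i+1}$.}
\end{equation}
For $i<h$, the \emph{parent} of $X$ is the newest version of level $i+1$ that is ready at time $s$.

The version $X$ runs its own filter on the block graph of $(F_s,I(X))$, where $I(X)$ is defined next. Let $\Act(X)$ be the set of edges that this filter activates during preprocessing. The \emph{candidates} of $X$ at time $t$ are
\[
\Cand_t(X)=\Act(X)\cup J(s,t].
\]
At level $h$, the set $I(X)$ consists of all edges of $G_s$ outside $F_s$. At a lower level, it consists of the edges of $\Cand_s(Y)$ that are in $G_s$ but not in $F_s$, where $Y$ is the parent of $X$.

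\paragraph{Snapshots.}
While it is live, $X$ owns a \emph{snapshot}, made of a balanced search tree for the edges of $G_s$ and the structure of Fact~\ref{fact:trees} for $F_s$. Each level has four snapshots, which initially hold $(G_0,F_0)$ and are used in rotation. A new version brings its snapshot forward to time $s$ by replaying at most $2^{i+2}$ recorded updates and forest changes.

\paragraph{Schedule.}
To \emph{build} $X$, we bring its snapshot forward, compute $I(X)$ and the block graph, and preprocess the filter. This work is spread evenly over updates $s+1,\dots,s+2^{i-1}$. By \eqref{eq:recent}, the parent is live throughout this period.

To \emph{process} an update, $X$ kills the blocks that the update newly damages. During each of the next $2^{i-1}$ updates, $X$ processes two of the updates made since time $s$, in order. It has caught up at time $s+2^i$, and from then on it processes each update on arrival. The versions with $s=0$ are built during preprocessing, from level $h$ downward, and process every update on arrival.

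\paragraph{Handling update $t$.}
\begin{enumerate}
\item Every live version that started before time $t$ does its scheduled work.
\item Suppose an edge $e$ is inserted. If it joins two trees, add it to $F$. Otherwise, in the \MSF{} case, let $f$ be the heaviest edge on the tree path between its ends, and exchange $e$ and $f$ if $f$ is heavier. If an edge has become a non-tree edge, append it to the journal.
\item Suppose a tree edge is deleted. Remove it from $F$, and let $S$ be the node set of one of the two resulting trees. Call an edge of $G_t$ \emph{crossing} if exactly one of its ends is in $S$. Let $X_1$ be the newest ready version of level $1$. If $\Cand_t(X_1)$ contains a crossing edge, add one to $F$, choosing the lightest in the \MSF{} case.
\end{enumerate}
Only the last $O(2^h)$ updates and their journal entries are ever read, so older ones are discarded.

\subsection{Analysis}

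\begin{claim}\label{clm:size}
A version $X$ of level $i$ computes $I(X)$ from a list of at most $10\rho2^i$ edges. Step~3 scans at most $10\rho$ edges.
\end{claim}

\begin{proof}
In one update, at most $4h$ versions each process at most two updates, and each of these causes at most two kills. So the journal grows by at most $\rho$ entries per update.

At level $h$ the list has at most $n^2\le2^h$ edges. At level $i<h$, induction gives $|\Act(Y)|\le5\rho2^i+\beta$ for the parent $Y$. By \eqref{eq:recent}, the journal contributes at most $\rho2^{i+2}$ further edges. The sum is at most $10\rho2^i$. The same calculation with $i=0$ applies to Step~3.
\end{proof}

\begin{claim}\label{clm:correct}
Suppose that $F_0,\dots,F_{t-1}$ are correct and that all filters satisfy the cycle condition. If there is a crossing edge in Step~3, then $\Cand_t(X_1)$ contains one. In the weighted case it contains the lightest one.
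\end{claim}

\begin{proof}
Let $X_{i+1}$ be the parent of $X_i$, and let $s_i$ be the start time of $X_i$. By \eqref{eq:recent}, we have $t-s_i<\sum_{j\le i}2^{j+1}<2^{i+2}$. So each $X_i$ is live and has processed all updates up to and including update $t$.

We prove the claim for $\Cand_t(X_i)$ by downward induction on $i$. Let $e$ be a crossing edge, taken from $\Cand_t(X_{i+1})$ if $i<h$. In the weighted case take the lightest. If $e\in J(s_i,t]$, we are done. Otherwise $e$ has been a non-tree edge ever since time $s_i$, and for $i<h$ it belongs to $\Cand_{s_i}(X_{i+1})$. Hence $e\in I(X_i)$. Every edge that is active in $X_i$ lies in $\Cand_t(X_i)$, so we may assume that $e$ is dormant.

By the cycle condition and Lemma~\ref{lem:lift}, $e$ lies on a cycle of $G_t$ whose other edges are active in $X_i$ or belong to $F_{s_i}$. This cycle has a second crossing edge $e'$. In the weighted case $e'$ is lighter than $e$, which is impossible. In the unweighted case an edge leaves the forest only when it is deleted, so no undeleted edge of $F_{s_i}$ is crossing. Thus $e'$ is active, and it lies in $\Cand_t(X_i)$.
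\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Insertions are handled by the usual exchange rule, and deleting a non-tree edge does not affect $F$. With Claim~\ref{clm:correct}, induction shows that $F$ is correct as long as the cycle conditions hold.

By Claim~\ref{clm:size}, building a version of level $i$ takes $O(\rho2^i(t_p+\log n))$ time. This is $O(\rho(t_p+\log n))$ per update. Processing an update costs a version $O(t_u+\log n)$ time, and Steps~2 and~3 take $O(\rho\log n)$ time. Summing over the $O(h)$ live versions gives the update time.

Preprocessing creates $4h$ snapshots, each in $O((n+m)\log n)$ time. The input sizes of the initial versions satisfy $M_h\le m$ and $M_i\le M_{i+1}/4+\beta$, so they sum to $O(m+h\beta)$. This gives the preprocessing time.

For randomized filters, the input of each filter is determined before it draws any random bits. The adversary and the rest of the algorithm together choose its kills adaptively, as Definition~\ref{def:filter} allows. In the Monte Carlo case, we take a union bound over the $O(n^c+h)$ filters.

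In the Las Vegas case, when a filter gives up, we finish the update by scanning all edges. We then preprocess the current graph and forest afresh, repeating until this succeeds. An update is slow only if a filter started during the preceding $2^{h+2}$ updates gives up. The expected number of such filters is $O(n^2\log n)$. Conditioned on the history before its start, each of them w.h.p.\ never gives up. So each update is fast w.h.p.
\end{proof}

\section{Random Walk Tools}\label{sec:walks}

In this section, $H$ is a multigraph with $N\le n^2$ nodes and maximum degree at most a constant $D$. The parameter $\alpha$ is a power of two with $1/\polylog n\le\alpha\le1/\log n$.

Give each node $D$ ports. Each incident non-loop edge uses one port, and the unused ports lead back to the node itself. Following a uniformly random port is a Markov chain with the symmetric transition matrix $W=\mathrm{Id}-L_H/D$, where $L_H$ is the Laplacian. By a \emph{random walk} we mean this chain, stopped with probability $\alpha$ before each step. The endpoint of the random walk from $v$ has distribution
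\[
p_v=\alpha\sum_{j\ge0}(1-\alpha)^jW^j\mathbf 1_v .
\]
By symmetry, $p_u(v)=p_v(u)$. Define $d(u,v)=\|p_u-p_v\|_1$.

\subsection{Neighbors Have Similar Walks}

\begin{lem}\label{lem:entropy}
$\sum_{uv\in E(H)}d(u,v)^2\le2\alpha DN\ln N$.
\end{lem}

\begin{proof}
It suffices to treat each connected component separately, so assume that $H$ is connected. Then every $p_x$ is positive. The identity $p_x=\alpha\mathbf 1_x+(1-\alpha)Wp_x$ gives $L_Hp_x=\frac{\alpha D}{1-\alpha}(\mathbf 1_x-p_x)$. Taking the inner product with $\ln p_x$, we get
\[
\sum_{uv\in E(H)}\big(p_x(u)-p_x(v)\big)\ln\frac{p_x(u)}{p_x(v)}
=\frac{\alpha D}{1-\alpha}\Big(\ln p_x(x)+\sum_vp_x(v)\ln\frac1{p_x(v)}\Big)
\le2\alpha D\ln N .
\]
Now sum over $x$ and use $p_x(u)=p_u(x)$. The edge $uv$ contributes $\mathrm{KL}(p_u\|p_v)+\mathrm{KL}(p_v\|p_u)$ to the left side. This is at least $d(u,v)^2$ by Pinsker's inequality.
\end{proof}

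\subsection{Sketching the Walks}

\begin{lem}\label{lem:sketch}
Let $1/\polylog n\le\zeta\le1/2$. There is a random vector $y$, indexed by the nodes, such that for all $u,v$:
\begin{enumerate}
\item[(a)] $\Pr[|y_u-y_v|\ge\theta]\le8(d(u,v)+\zeta)/\theta$ for every $\theta>0$;
\item[(b)] if $d(u,v)\ge1000\zeta$, then $\Pr[|y_u-y_v|\ge d(u,v)/16]\ge1/3$.
\end{enumerate}
We can draw $O(\log n)$ independent copies of $y$ in $O(N\alpha^{-1}\log(1/\zeta)\log\log n)$ total time. This uses a table that does not depend on $H$ and is built once in $o(n)$ time.
\end{lem}

Let $\ell=\lceil2\log n\rceil$. For each node $x$, independently, let $\xi_x=\pm2^{g_x}$. The sign is uniform, and $g_x\in\{0,\dots,\ell\}$ satisfies $\Pr[g_x\ge j]=2^{-j}$ for $0\le j\le\ell$. Then $\E|\xi_x|\le\ell+1$. Also, $\Pr[|\xi_x|\ge s]$ is at most $1/s$ for all $s>0$, and at least $\min\{1,1/(2s)\}$ for $0<s\le2^\ell$. The entry $y_v$ will approximate $\langle p_v,\xi\rangle$.

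\begin{claim}\label{clm:stable}
For every vector $a$ and every $\theta>0$,
\[
\Pr[|\langle a,\xi\rangle|\ge\theta]\le3\|a\|_1/\theta
\qquad\text{and}\qquad
\Pr[|\langle a,\xi\rangle|\ge\|a\|_1/8]\ge0.43 .
\]
\end{claim}

\begin{proof}
We may assume $\|a\|_1=1$. Some term $a_x\xi_x$ has magnitude at least $\theta$ with probability at most $1/\theta$. If we replace such terms by zero, the terms are independent, have mean zero, and have second moments at most $\int_0^\theta2s\cdot|a_x|/s\,ds=2\theta|a_x|$. By Chebyshev's inequality, their sum has magnitude at least $\theta$ with probability at most $2/\theta$. This proves the first bound.

The entries with $|a_x|\ge1/(2N)$ have total magnitude at least $1/2$. For each of them, $|a_x\xi_x|\ge1/8$ with probability at least $\min\{1,4|a_x|\}$. So some term has magnitude at least $1/8$ with probability at least $1-e^{-2}$. Fix all magnitudes, pick such a term, and fix all other signs. At least one of its two signs gives $|\langle a,\xi\rangle|\ge1/8$. Finally, $(1-e^{-2})/2>0.43$.
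\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sketch}]
Let $k=\lceil\alpha^{-1}\ln(12/\zeta)\rceil$, and let $\eta$ be the largest power of two not exceeding $\zeta/(4k(\ell+2))$. Let $\rd(s)=0$ if $|s|<\eta$. Otherwise, let $\rd(s)$ be $s$ truncated toward zero to $1+\log(1/\eta)$ significant bits. Then $|\rd(s)|\le|s|$ and $|s-\rd(s)|\le\eta(1+|s|)$. Starting from $y=0$, repeat the following $k$ times:
\begin{equation}\label{eq:iterate}
y\leftarrow\rd\big(\alpha\xi+(1-\alpha)Wy\big).
\end{equation}

\emph{Accuracy.}
Without rounding, the result at $v$ would be $\langle\tilde p_v,\xi\rangle$, where $\tilde p_v$ is the sum of the first $k$ terms of $p_v$. We have $\|p_v-\tilde p_v\|_1=(1-\alpha)^k\le\zeta/12$. By induction, every number being rounded has expected magnitude at most $\ell+1$. Each rounding therefore has expected absolute error at most $\eta(\ell+2)$. As $W$ is stochastic, $\E|y_v-\langle\tilde p_v,\xi\rangle|\le k\eta(\ell+2)\le\zeta/4$. Applying Markov's inequality and Claim~\ref{clm:stable}, each with threshold $\theta/2$, gives
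\[
\Pr[|y_v-\langle p_v,\xi\rangle|\ge\theta]\le\zeta/\theta\qquad\text{for all }\theta>0 .
\]
Write $d=d(u,v)$, and use Claim~\ref{clm:stable} with $a=p_u-p_v$. Splitting $\theta$ as $\theta/2+\theta/4+\theta/4$ bounds the probability in (a) by $(6d+8\zeta)/\theta$. Allowing an error of $d/32$ at each of $u$ and $v$ shows that the probability in (b) is at least $0.43-64\zeta/d\ge1/3$.

\emph{Running time.}
Every nonzero entry of $y$ and $\xi$ has magnitude between $\eta=1/\polylog n$ and $2^\ell$. It is thus a floating-point number with $O(\log\log n)$ bits. In \eqref{eq:iterate}, the new $y_v$ is a fixed function of $D+1$ such numbers, namely $\xi_v$ and the old values behind the ports of $v$.

Pack $\Theta(\log n/\log\log n)$ copies together, so that their operands at one node occupy at most $\frac12\log n$ bits. A single lookup in a table with $\sqrt n$ entries then updates that node in all these copies. So the iterations take $O(Nk\log\log n)$ time in total. Drawing $\xi$ and unpacking the results take $O(N\log n)$ time.
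\end{proof}

\begin{cor}[Similarity test]\label{cor:test}
Let $\epsilon\in(0,1]$ be a constant. After $O(N\alpha^{-1}\log\log n)$ preprocessing time, any pair of nodes can be tested in $O(\log n)$ time. W.h.p., the test accepts all pairs with $d(u,v)\le2^{-13}\epsilon$ and rejects all pairs with $d(u,v)>\epsilon$.
\end{cor}

\begin{proof}
Use Lemma~\ref{lem:sketch} with $\zeta=2^{-13}\epsilon$. Reject a pair if $|y_u-y_v|\ge\epsilon/16$ in more than a sixth of the copies. In one copy, this inequality holds with probability at most $1/32$ for a pair of the first kind, and at least $1/3$ for a pair of the second kind. Chernoff bounds and a union bound over all pairs finish the proof.
\end{proof}

\subsection{Pruning by Sampling}

\begin{lem}[Pruning]\label{lem:prune}
Suppose nodes of $H$ are killed one at a time, by an adversary who sees all earlier random choices. After $O(N)$ preprocessing time, we can maintain a growing set of \emph{pruned} nodes that contains the dead nodes. A kill prunes nodes only in its own connected component. W.h.p., the following hold for every kill.
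\begin{enumerate}
\item[(a)] Afterwards, the random walk from any unpruned node visits a dead node with probability at most $1/5$.
\item[(b)] It prunes at most $\Gamma=O(1/\alpha)$ nodes.
\item[(c)] It takes $O(\alpha^{-2}\log n)$ time.
\end{enumerate}
\end{lem}

All walks here take place in the original graph $H$, including its dead nodes. Let $K=\Theta(\log n)$ be a sufficiently large integer, and let $R=20K/\alpha$. Each node $v$ has a counter $\kappa_v$, initially $K$. When $z$ is killed, we do the following.
\begin{enumerate}
\item Prune $z$.
\item Run $R$ independent random walks from $z$. The endpoint of each walk receives a \emph{hit}.
\item For each hit on a node $v$ that is still unpruned, prune $v$ with probability $1/\kappa_v$. If it is not pruned, decrease $\kappa_v$ by one.
\end{enumerate}
A node that has received $K$ hits is certainly pruned. Pruning at exactly the $K$th hit would allow the adversary to bring many nodes close to the threshold and then push them over together. The coins in Step~3 prevent this.

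\begin{proof}[Proof of Lemma~\ref{lem:prune}]
(a) Fix $v$, and let $Z$ be the current set of dead nodes. Let $q$ be the probability that the random walk from $v$ visits $Z$. Its expected number of visits to $z$ is $p_v(z)/\alpha=p_z(v)/\alpha$. Therefore
\[
\mu:=R\sum_{z\in Z}p_z(v)\ge R\alpha q=20Kq .
\]
Let $B$ be the number of hits that $v$ has received. A walk from $z$ multiplies $2^{-B}$ by a factor whose conditional expectation is $1-p_z(v)/2\le e^{-p_z(v)/2}$. So $2^{-B}e^{\mu/2}$ is a supermartingale over the sequence of kills, and it starts at $1$. If $v$ is unpruned and $q>1/5$, its value exceeds $2^{-K}e^{2K}>e^K$. By Ville's inequality, this ever happens with probability at most $e^{-K}$. Take a union bound over $v$.

(b) Fix $i\le N$ and a node $z$. Consider the experiment in which the adversary makes its first $i-1$ kills, and we then run the procedure on $z$, whatever the adversary would have chosen. It suffices to bound the number of pruned nodes w.h.p.\ in each of these $N^2$ experiments.

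Let $a_v$ be the number of hits on $v$ in this last call, so that $\sum_va_v=R$. The vector $a$ is independent of everything before the call. Condition on it, and follow the quantity
\[
\Phi=\prod_{v\text{ unpruned}}\Big(1+\frac{a_v}{\kappa_v}\Big)
\]
through the first $i-1$ kills. Initially $\Phi\le e^{R/K}=e^{20/\alpha}$. After a hit on an unpruned node $v$ with counter $\kappa\ge2$, the expected value of its factor is
\[
\frac1\kappa+\frac{\kappa-1}{\kappa}\Big(1+\frac{a_v}{\kappa-1}\Big)=1+\frac{a_v}{\kappa},
\]
which is its old value. Step~1 and hits with $\kappa=1$ can only decrease $\Phi$. Hence $\E\Phi\le e^{20/\alpha}$ just before the last call.

Given the state at that point, Step~3 of the last call prunes each remaining node $v$ independently, with probability $\min\{1,a_v/\kappa_v\}$. The number $P$ of nodes it prunes therefore satisfies $\E\,2^P\le\E\Phi\le e^{20/\alpha}$. By Markov's inequality, $\Pr[P>29/\alpha+c\log n]\le n^{-c}$. Since $\log n\le1/\alpha$, this proves (b).

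(c) By a Chernoff bound, the $R$ walks have at most $2R/\alpha$ steps in total w.h.p.
\end{proof}

\section{Monte Carlo Dynamic \SF{} with \texorpdfstring{$O(\log^4n\log\log n)$}{O(log4 n log log n)} Update Time}\label{sec:mc}

Theorem~\ref{thm:mc} follows from Theorem~\ref{thm:reduction} and the next lemma.

\begin{lem}\label{lem:mcfilter}
There is a Monte Carlo edge filter with $D=O(1)$, $\beta=O(\log n)$, $t_p=O(\log n\log\log n)$ and $t_u=O(\log^3n)$.
\end{lem}

Let $\gamma=2^{-23}$. Choose a constant $D\ge3$ with $(eD/3)^{3/D}\le e^{\gamma/128}$. Let $\alpha$ be the largest power of two not exceeding $\gamma^2/(12\ln n)$. Let $\beta=\Theta(\log n)$ be sufficiently large, and in particular at least $D\Gamma$. If $M\le\beta$, we activate every edge. So assume $M>\beta$, which gives $N\le3M/D$.

\subsection{Walks in a Random Subgraph}

Let $H$ contain each edge of $A$ independently with probability $1/8$. In this section, $p_v$ and $d$ refer to walks in $H$. Lemma~\ref{lem:entropy} controls $d$ on the edges of $H$, and we need to extend this to the edges that were not sampled.

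\begin{lem}\label{lem:sample}
W.h.p., at most $M/16$ edges $uv$ of $A$ have $d(u,v)>2^{-13}$.
\end{lem}

\begin{proof}
For a partition $\Pi$ of the nodes, let $\partial\Pi$ be the set of edges of $A$ that join different parts. We first show that w.h.p.
\begin{equation}\label{eq:partitions}
|\partial\Pi|\le16\,|\partial\Pi\cap E(H)|+\gamma M\qquad\text{for every partition }\Pi .
\end{equation}
The set $\partial\Pi$ is determined by a spanning forest of $A-\partial\Pi$, which has fewer than $3M/D$ edges. So the number of distinct sets $\partial\Pi$ is at most
\[
\sum_{j\le3M/D}\binom Mj\le(eD/3)^{3M/D}\le e^{\gamma M/128}.
\]
By a Chernoff bound, a fixed set of at least $\gamma M$ edges has less than a sixteenth of its edges in $H$ with probability at most $e^{-\gamma M/64}$. Thus \eqref{eq:partitions} fails with probability at most $e^{-\gamma M/128}$, which is small enough because $M>\beta$.

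Fix $H$ satisfying \eqref{eq:partitions}. For the analysis only, draw an infinite sequence of independent uniform pairs $(x,s)\in V(A)\times[0,1]$. Label each node $v$ by the $x$ of the first pair with $s<p_v(x)$, and let $\Pi$ group the nodes by label.

The label of $v$ has distribution $p_v$, so $u$ and $v$ are separated with probability at least $d(u,v)/2$. They are separated only if the first pair that qualifies for one of them does not qualify for both. This has probability $d(u,v)/\sum_x\max\{p_u(x),p_v(x)\}\le d(u,v)$. Taking expectations in \eqref{eq:partitions} gives
\[
\frac12\sum_{uv\in E(A)}d(u,v)\le16\sum_{uv\in E(H)}d(u,v)+\gamma M .
\]
By Cauchy--Schwarz and Lemma~\ref{lem:entropy}, the sum on the right is at most
\[
\sqrt{M\cdot2\alpha DN\ln N}\le M\sqrt{12\alpha\ln n}\le\gamma M.
\]
Hence $\sum_{uv\in E(A)}d(u,v)\le34\gamma M$. At most $34\cdot2^{13}\gamma M<M/16$ terms of this sum exceed $2^{-13}$.
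\end{proof}

\subsection{The Filter}

\paragraph{Preprocessing.}
Sample $H$. Apply the test of Corollary~\ref{cor:test} on $H$, with $\epsilon=1$, to the two ends of every edge of $A$. Activate the edges of $H$ and the rejected edges. Initialize Lemma~\ref{lem:prune} on $H$.

\paragraph{Handling $\Kill(z)$.}
Pass $z$ to the pruning procedure. Activate all edges of $A$ that are incident to newly pruned nodes.

\begin{proof}[Proof of Lemma~\ref{lem:mcfilter}]
W.h.p., $H$ has at most $3M/16$ edges. By Lemma~\ref{lem:sample} and Corollary~\ref{cor:test}, at most $M/16$ edges are rejected. So at most $M/4$ edges start active. The bounds on $t_p$, $t_u$ and $\beta$ follow from Corollary~\ref{cor:test} and Lemma~\ref{lem:prune}, because $1/\alpha=O(\log n)$. If an operation is about to exceed a time or size bound, we cut it short. W.h.p.\ this never happens.

It remains to check the cycle condition. Let $uv$ be dormant. It was accepted, so $d(u,v)\le1$. The random walks from $u$ and from $v$ can therefore be coupled to end at the same node with probability at least $1/2$. Both $u$ and $v$ are unpruned, so each walk visits a dead node with probability at most $1/5$. Since $1/2-2/5>0$, there is a path from $u$ to $v$ in $H$ with no dead node. Its edges are active, and with $uv$ it forms the required cycle.
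\end{proof}

\section{Las Vegas Dynamic \SF{} with \texorpdfstring{$\log^{9+o(1)}n$}{log(9+o(1)) n} Update Time}\label{sec:lv}

Theorem~\ref{thm:lv} follows from Theorem~\ref{thm:reduction} and the next lemma.

\begin{lem}\label{lem:lvfilter}
There is a Las Vegas edge filter with $D=32$, $\beta=\log^{3+o(1)}n$, $t_p=\log^{4+o(1)}n$ and $t_u=\log^{7+o(1)}n$.
\end{lem}

If $M<D$, we activate every edge. Otherwise $N\le3M/32$. Let $1/\alpha=\Theta(\log^3n(\log\log n)^2)$, with a sufficiently large constant.

\subsection{Clustering}

For a node set $C$, let $p_v$ and $d$ refer to walks in the induced graph $A[C]$. Let $\epsilon=1/100$ and $\delta=2^{-13}\epsilon$. Call $C$ \emph{mixed} if at most a $1/200$ fraction of the pairs in $C\times C$ have $d(u,v)>\delta$.

\begin{lem}\label{lem:cluster}
In $O(N\alpha^{-1}\log n(\log\log n)^2)$ time, we can partition the nodes of $A$ into clusters so that at most $N$ edges join different clusters, and w.h.p.\ every cluster is mixed.
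\end{lem}

\begin{proof}
Let $\nu=\delta/38400$ and $\phi=\nu/(2\ln n)$. Start with a single cluster. For a cluster $C$, draw $O(\log n)$ copies of $y$ from Lemma~\ref{lem:sketch} on $A[C]$, with $\zeta=1/\log^2n$. For each copy, choose a uniform shift $\sigma\in[0,1)$ and partition $C$ by the value of $\lfloor y_v+\sigma\rfloor$. (The entries of $y$ are multiples of $\eta^2$, so $\sigma$ needs only that precision.) Call the partition \emph{good} if it cuts at most $\phi|C|$ edges and each part has at most $(1-\nu)|C|$ nodes. If some partition is good, recurse on its parts. Otherwise $C$ is final.

A node belongs to at most $\ln N/\nu$ clusters that are split, so at most $\phi N\ln N/\nu\le N$ edges are cut. Each level of the recursion takes $O(N\alpha^{-1}(\log\log n)^2)$ time. It remains to show that if $C$ is not mixed, then each partition is good with probability at least $\nu$.

Given $y$, nodes $u$ and $v$ are separated with probability $\min\{1,|y_u-y_v|\}$. By Lemma~\ref{lem:sketch}(b), the expected fraction of separated pairs is at least $\frac1{200}\cdot\frac13\cdot\frac\delta{16}=4\nu$. So this fraction is at least $2\nu$ with probability at least $2\nu$. In that case no part has more than $(1-\nu)|C|$ nodes.

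Integrating Lemma~\ref{lem:sketch}(a) over $\theta\in[\zeta,1]$ shows that an edge $uv$ is cut with probability at most $\zeta+8(d(u,v)+\zeta)\ln(1/\zeta)$. By Lemma~\ref{lem:entropy} and Cauchy--Schwarz, the expected number of cut edges is
\[
O\big(|C|\,(\sqrt{\alpha\log n}+\zeta)\log\log n\big).
\]
By the choice of $\alpha$, this is at most $\nu\phi|C|$. So more than $\phi|C|$ edges are cut with probability at most $\nu$, and the partition is good with probability at least $2\nu-\nu$.
\end{proof}

\subsection{The Filter}

The filter gives up whenever an operation is about to exceed a time or size bound, or a kill is about to prune more than $\Gamma$ nodes. It also gives up in the cases named below.

\paragraph{Preprocessing.}
Compute the clusters of Lemma~\ref{lem:cluster}, and activate the edges between clusters. Then do the following for each cluster $C$.
\begin{enumerate}
\item Pick $O(\log n)$ random nodes $x\in C$, and test all pairs $(x,v)$ with $v\in C$, using Corollary~\ref{cor:test} with $\epsilon=1/100$. Choose an $x$ for which at least $0.99|C|$ nodes $v$ are accepted. These nodes form the \emph{core} of $C$. Give up if there is no such $x$.
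\item Compute a spanning forest $T_C$ of $A[C]$. Give up if the core is not contained in one of its trees.
\item Activate the edges of $T_C$ and all edges incident to nodes of $C$ outside the core. Initialize Lemma~\ref{lem:prune} on $A[C]$.
\end{enumerate}
Call a node \emph{safe} if it is in the core and unpruned. We store $T_C$ using Fact~\ref{fact:trees}, with the safe nodes marked.

\paragraph{Handling $\Kill(z)$ for $z\in C$.}
\begin{enumerate}
\item Pass $z$ to the pruning procedure, and activate all edges incident to newly pruned nodes.
\item Activate all edges incident to the next $100\Gamma$ nodes in a fixed list of the nodes of $C$. If the list is exhausted, \emph{retire} $C$: stop here, and do nothing on later kills in $C$.
\item Remove the edges at $z$ from $T_C$.
\item While two or more trees of $T_C$ contain safe nodes, take one with the fewest, and run a random walk from one of its safe nodes. The walk \emph{succeeds} if it has at most $3/\alpha$ steps, visits no dead node, and ends at a safe node of another tree. In that case, activate its edges and add them to $T_C$ one by one, skipping those that close a cycle. Give up if this loop needs more than $\Theta(\log n)$ walks.
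\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:lvfilter}]
Suppose the filter has not given up. In every cluster that is not retired, the safe nodes lie in one tree of $T_C$. This tree has only active edges and no dead node. Every dormant edge joins two safe nodes of such a cluster. So the cycle condition holds with certainty.

At most $2N+0.01ND<M/4$ edges start active. After Step~3 of a kill, at most $D$ trees contain safe nodes, and we find them through the former neighbors of $z$ in $T_C$. Each successful walk reduces their number. So a kill activates at most $101D\Gamma+3D/\alpha=O(1/\alpha)$ edges. The running times are dominated by Lemmas~\ref{lem:cluster} and~\ref{lem:prune}. This gives the stated parameters.

We now show that w.h.p.\ the filter never gives up. Assume that the guarantees of Lemma~\ref{lem:cluster}, Corollary~\ref{cor:test} and Lemma~\ref{lem:prune} have held so far. In a mixed cluster, at least half of the nodes $x$ satisfy $d(x,v)\le\delta$ for at least $0.99|C|$ nodes $v$. So a core is found w.h.p. Any two core nodes have $d(u,v)\le0.02$. Their distributions overlap, so they lie in the same component of $A[C]$.

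By symmetry, the average of $p_u$ over $u\in C$ is the uniform distribution $\pi$ on $C$. Hence each core node $v$ satisfies
\[
\|p_v-\pi\|_1\le0.02+0.01\cdot2=0.04.
\]
While $C$ is not retired, Step~2 ensures that at most $|C|/100$ of its nodes are pruned. So at least $0.98|C|$ nodes are safe, and at least $0.49|C|$ of them lie outside the tree chosen in Step~4. The walk ends at one of these with probability at least $0.47$. It visits a dead node with probability at most $0.2$, and it is too long with probability at most $e^{-3}<0.05$. Each walk therefore succeeds with probability at least $0.2$, conditioned on the past. Fewer than $D$ successes are needed, so $O(\log n)$ walks suffice w.h.p.
\end{proof}

\section{Deterministic Dynamic \MSF{} with \texorpdfstring{$2^{O(\sqrt{\log n})}$}{exp(O(sqrt(log n)))} Update Time}\label{sec:det}

A \emph{trail} is a nonempty walk with no repeated edge. For $\Delta,L,\tau\ge1$, a \emph{$(\Delta,L,\tau)$-packing algorithm} is given a multigraph with $N$ nodes and $M'$ edges, where $\Delta N\le M'\le n^2$. It deterministically finds at least $M'/L$ edge-disjoint closed trails in $O(\tau M')$ time. We take $\Delta$ and $L$ to be integers.

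\subsection{Reduction to Cycle Packing}

\begin{thm}\label{thm:packing}
A $(\Delta,L,\tau)$-packing algorithm yields a deterministic weighted edge filter with $\beta,t_u=O(\Delta L)$ and $t_p=O(\tau L)$. Hence it yields a deterministic dynamic \MSF{} algorithm with worst-case update time $O(\Delta L(\tau L+\log n)\log^2n)$.
\end{thm}

\begin{proof}
Let $D=12\Delta$ and $\beta=4LD$. If $M<D$, activate every edge. Otherwise $\Delta N\le M/4$.

To preprocess, start with all edges active. While more than $M/4$ edges are active, run the packing algorithm on them. Make the heaviest edge of each closed trail dormant, and record the trail as its \emph{witness}. Each pass makes at least $M/(4L)$ edges dormant, so there are at most $4L$ passes, and $t_p=O(\tau L)$.

A node lies on at most $D$ witnesses from each pass, and we store with it a list of these at most $\beta$ witnesses. The operation $\Kill(z)$ activates every dormant edge whose witness contains $z$.

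We prove the cycle condition by induction on weight. Let $e$ be dormant. Its witness has no dead node, and the rest of the witness joins the ends of $e$ by lighter edges. If one of these edges is dormant, replace it by the path that the induction hypothesis provides. The result joins the ends of $e$ by lighter active edges and avoids dead nodes, so it contains the required path. The update time now follows from Theorem~\ref{thm:reduction}.
\end{proof}

\subsection{Packing by Pairing}

The next lemma is essentially due to Parter and Yogev \cite{PY19}. We include a short proof.

\begin{lem}\label{lem:pairing}
Let $r=\lceil\sqrt{2\log n}\,\rceil$. There is a $(2^{2r+1},2^{r+1},1)$-packing algorithm.
\end{lem}

\begin{proof}
Let $b=2^r$. Since $b^r\ge n^2\ge N$, we can give the nodes distinct labels with $r$ digits in base $b$. For $j=0,\dots,r$, we construct a family of $M_j$ edge-disjoint trails such that the labels of the two ends of each trail agree in their first $j$ digits. For $j=0$, the trails are the single edges, directed arbitrarily.

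In round $j\ge1$, put each trail into one of $bN$ buckets, according to its first node and the $j$th digit of its last node. Pair up the trails within each bucket, discarding at most one per bucket. A pair consists of a trail from $v$ to $x$ and a trail from $v$ to $x'$. Join them into a trail from $x$ to $x'$. The labels of $x$ and $x'$ agree with that of $v$ in the first $j-1$ digits, and with each other in digit $j$, as required.

After round $r$ every trail is closed. We have $M_j\ge(M_{j-1}-bN)/2$, that is, $M_j+bN\ge(M_{j-1}+bN)/2$. Since $bN\le M'/2^{r+1}$, it follows that
\[
M_r\ge M'/2^r-bN\ge M'/2^{r+1}.
\]
We represent a trail by its two ends and pointers to its two halves, and expand the trails only at the end. Round $j$ then takes $O(M'/2^{j}+bN)$ time, and the total is $O(M')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Lemma~\ref{lem:pairing} and Theorem~\ref{thm:packing} give a deterministic weighted filter with $\beta,t_u=O(2^{3r})$ and $t_p=O(2^r)$. By Theorem~\ref{thm:reduction}, the update time is $O(2^{4r}\log^2n)=2^{O(\sqrt{\log n})}$, and the preprocessing time is $(n+m)2^{O(\sqrt{\log n})}$.
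\end{proof}

\end{document}
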